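\documentclass[letterpaper,12pt]{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\site}{\operatorname{site}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}

\title{Labels of $O(n^{1/2-\epsilon})$ Bits Supporting Distance Queries in Unweighted Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
We show that the vertices of any unweighted undirected planar graph on $n$ vertices can be given labels of $O(n^{8/17}\lg^2 n)$ bits\footnote{Throughout, $\lg n=\lceil\log_2 n\rceil$.} such that the exact distance between two vertices can be computed from their labels alone.
Since 2001 the optimal label length has been known to lie between $\Omega(n^{1/3})$ and roughly $\sqrt n$, and it has been open whether the exponent $1/2$ can be lowered.
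Our result answers this question, and shows that unweighted planar graphs have polynomially shorter labels than weighted ones.

The main tool is an index, resembling succinct geometric indexes, that lets one label make use of a few sampled distances stored in the other.
We also obtain labels of $O(D^{8/9}\lg^3 n)$ bits for planar graphs of diameter $D$, and labels of strongly sublinear length for the edit distances between substrings of two strings.
\end{abstract}

\section{Introduction}

Finding the distance between two vertices is one of the most basic queries on a graph.
A \emph{distance labeling scheme}~\cite{peleg} is a distributed data structure for this query.
An encoder, which sees the graph, assigns a bit string called a \emph{label} to each vertex.
A decoder receives the labels of two vertices, and nothing else, and must output their distance.
The cost of the scheme is the length of the longest label.
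Gavoille, Peleg, P\'erennes and Raz~\cite{gppr} showed that the optimal length is $\Theta(\lg^2 n)$ bits for trees and $\Theta(n)$ bits for general unweighted graphs.

For planar graphs, even the exponent is unknown.
Storing the distances to a hierarchy of separators gives labels of $O(\sqrt n\lg n)$ bits~\cite{gppr}.
This is nearly optimal when the edges have polynomially bounded integer lengths, as $\Omega(\sqrt n)$ bits are then necessary.
For unweighted planar graphs, Gavoille et al.\ proved a lower bound of $\Omega(n^{1/3})$ bits and left the gap open.
Gawrychowski and Uzna\'nski~\cite{gu} later removed the logarithmic factor from the upper bound.
To our knowledge, their $O(\sqrt n)$ is the best bound to date.
Polylogarithmic labels are known if distances may be approximated~\cite{thorup}.

Much more is known when the information can be kept in one place.
Abboud et al.~\cite{agmw} encoded all distances among $k$ vertices of an unweighted planar graph in $\min\{k^2,\sqrt{kn}\}$ bits, up to logarithmic factors.
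This is at most about $n^{1/3}$ bits per vertex, so counting distance matrices cannot raise the exponent of the lower bound.
Exact distance oracles now achieve almost linear space and construction time with polylogarithmic query time~\cite{cgmw19,lp21,mp26}.
Li and Parter~\cite{lp19} showed that the distance vectors to the $k$ vertices of a face fall into only polynomially many \emph{patterns}.
Patterns have since been used in oracles and in compression~\cite{fmw21,mww}, and Fredslund-Hansen, Mozes and Weimann~\cite{fmw26} recently proved that there are $O(k^2)$ of them.
The savings in all these results come from tables shared by many vertices, and the decoder of a labeling scheme has no shared table.

A different way to save space comes from computational geometry.
The \emph{succinct geometric indexes} of Bose et al.~\cite{bchmm} are small because they rely on data that is stored elsewhere.
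Their point location index partitions a planar triangulation into regions at two levels, using separators of the dual graph.
It stores only what is needed to reach a region, and recovers the rest from the order in which the points are listed.

The labels in this paper resemble these indexes.
One label is an index, and the data stored elsewhere is a sparse sample of distances in the other label.
The triangulation that we partition is not the input graph, but one whose vertices are patterns.
The index needs a table of corrections, one for each region and each block of separator vertices.
We do not store this table, but recover its entries from an ordering of the regions, which planarity makes cheap to describe.

\subsection{Our Results}

Our main result is a distance labeling scheme for unweighted undirected planar graphs with labels of $O(n^{8/17}\lg^2 n)$ bits (Theorem~\ref{thm:main}).
The encoder and the decoder are deterministic and run in polynomial time.
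This settles the question of whether the optimal exponent is $1/2$.
It does not determine that exponent, which now lies between $1/3$ and $8/17<0.471$.

The core of the proof concerns vectors.
If a shortest path between $u$ and $v$ crosses a separator path of $k$ vertices, then their distance is $\min_j(a[j]+b[j])$, where $a$ and $b$ are distance vectors of length $O(k)$.
We show that labels of about $k^{8/9}$ bits determine this minimum (Theorem~\ref{thm:vectors}).
We then derive variants for graphs of small diameter and for small integer edge lengths, and an application to edit distance.

The triangulation of patterns comes from the theory of weakly separated sets~\cite{lz,dkk,ops}.
It implies the $O(k^2)$ bound of~\cite{fmw26}, for which we claim no novelty, and it is related to the quadratic-size planar emulators of Chang and Ophelders~\cite{co}.
Grouping vertices by their best separator vertex, as we do in Section~\ref{sec:index}, is the Voronoi technique of Cabello~\cite{cabello}.

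\section{Preliminaries}

Graphs are simple, undirected and unweighted unless stated otherwise, and $d_H(u,v)$ is the distance between $u$ and $v$ in $H$.
All numbers that we store are bounded in absolute value by a polynomial in $n$, and a \emph{word} has $O(\lg n)$ bits.
We often use the fact that two curves in a closed disk must meet if their four endpoints alternate along its boundary.

\subsection{Cyclic Vectors}

A \emph{vector} of length $k$ is a map $a\colon\Z_k\to\Z$.
Its \emph{positions} $0,\dots,k-1$ lie on a cycle, and an \emph{arc} is a set of cyclically consecutive positions.
\emph{Step $i$} of $a$ is $a[i]-a[i-1]$.
A vector is \emph{$L$-smooth} if all $k$ steps have absolute value at most $L$, and \emph{zigzag} if all $k$ steps are $\pm1$.
Two vectors are \emph{parallel} on a set of positions if their difference is constant there.
The \emph{minimum sum} of $a$ and $b$ is $\min(a+b)=\min_j(a[j]+b[j])$.

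\begin{definition}
Vectors $a$ and $a'$ are {\bf compatible} if there are no real number $\theta$ and positions $j_1,j_2,j_3,j_4$ in cyclic order such that $a-a'$ is less than $\theta$ at $j_1$ and $j_3$, and greater than $\theta$ at $j_2$ and $j_4$.
A family of vectors is compatible if every two of its members are.
\end{definition}

\subsection{Graph Separators}

We use two classical results.
The first is the $r$-division of Frederickson.

\begin{lemma}[\cite{fred}]
\label{lem:rdiv}
For every $r\ge1$, a connected planar graph on $N$ vertices is the union of $O(1+N/r)$ subgraphs, called pieces, with $O(r)$ vertices each, such that only $O(\sqrt r)$ vertices of each piece also belong to another piece.
\end{lemma}

The second is the fundamental cycle lemma of Lipton and Tarjan.

\begin{lemma}[\cite{lt}]
\label{lem:lt}
Consider a connected planar graph with nonnegative vertex weights and a rooted spanning tree.
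There are two tree paths starting at the root such that, after their vertices are removed, every component has at most $2/3$ of the total weight.
\end{lemma}

\subsection{Weakly Separated Sets}

Let $k\ge4$ be even.
Following Leclerc and Zelevinsky~\cite{lz}, two $(k/2)$-subsets $I,I'$ of $\Z_k$ are \emph{weakly separated} if there are no $i_1,i_2,i_3,i_4$ in cyclic order with $i_1,i_3\in I\setminus I'$ and $i_2,i_4\in I'\setminus I$.
Let $J_j$ be the arc $\{j+1,\dots,j+k/2\}$.
Oh, Postnikov and Speyer described the maximal collections of such sets.

\begin{lemma}[\cite{ops}]
\label{lem:ops}
Let $\cC$ be a collection of pairwise weakly separated $(k/2)$-subsets of $\Z_k$ that is maximal under inclusion.
Then $|\cC|=k^2/4+1$, and $\cC$ is the vertex set of a triangulated disk with the following properties.
\begin{enumerate}
\item[(a)] Its boundary vertices are $J_0,\dots,J_{k-1}$, in this order.
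\item[(b)] Adjacent sets differ by the exchange of one element.
\item[(c)] Let $v_0,\dots,v_{k-1}$ be the vertices of any convex $k$-gon in cyclic order. Placing each $I\in\cC$ at the point $\sum_{i\in I}v_i$ and drawing the edges straight gives a triangulation of a convex polygon.
\end{enumerate}
\end{lemma}

This disk is the \emph{plabic tiling} of $\cC$, with each tile triangulated by a fan.
The tiles are the families of at least three members of $\cC$ that share a $(k/2-1)$-subset or lie in a common $(k/2+1)$-set.
They are drawn as convex polygons and do not depend on the choice of the $v_i$.
The outer polygon is convex because the sets $J_j$ are exactly the $(k/2)$-subsets of the $v_i$ that a line can cut off.

\section{Minimum Sums of Compatible Vectors}
\label{sec:vectors}

In this section we design labels that determine the minimum sum of two vectors drawn from compatible families.
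We first reduce to zigzag vectors, and represent a family of these by a planar triangulation.
We then partition the triangulation and construct the index.
Finally, we use the partition at two levels to make both labels short.

\subsection{Reducing to Zigzag Vectors}

For a vector $a$ of length $t$ and an integer $L\ge1$, define a vector of length $2Lt$ by
\[
\tau_L(a)[p]=\min_{s\in\Z_t}\bigl(2a[s]+\|p-2Ls\|\bigr),
\]
where $\|x\|$ is the distance from $x$ to $0$ on the cycle $\Z_{2Lt}$.

\begin{lemma}
\label{lem:tent}
(a) The vector $\tau_L(a)$ is zigzag.
(b) If $b$ is $L$-smooth, then $\min(\tau_L(a)+\tau_L(b))=2\min(a+b)$.
(c) If $a$ and $a'$ are compatible, then so are $\tau_L(a)$ and $\tau_L(a')$.
\end{lemma}
\begin{proof}
The vector $\tau_L(a)$ is $1$-smooth and $\tau_L(a)[p]$ has the parity of $p$, which gives (a).

In (b), the left side is the minimum over $s,s'$ of $2a[s]+2b[s']+\|2Ls-2Ls'\|$.
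As $b$ is $L$-smooth, replacing $s'$ by $s$ does not increase this expression.

For (c), let $f=\tau_L(a)$ and $f'=\tau_L(a')$.
Suppose that $p_1,p_2,p_3,p_4$ are in cyclic order, and that $f-f'$ is less than $\theta$ at $p_1,p_3$ and greater than $\theta$ at $p_2,p_4$.
For $i\in\{1,3\}$, let $s_i$ attain the minimum that defines $f[p_i]$, and let $W_i$ be a shortest arc from $2Ls_i$ to $p_i$.
For $p\in W_i$ we have
\[
f[p]\le f[p_i]-\|p-p_i\| \quad\text{and}\quad f'[p]\ge f'[p_i]-\|p-p_i\|,
\]
so $f-f'<\theta$ on $W_i$.
Moreover, $2a[s_i]=f[p_i]-\|2Ls_i-p_i\|$ and $2a'[s_i]\ge f'[p_i]-\|2Ls_i-p_i\|$, so $2(a-a')[s_i]<\theta$.
For $i\in\{2,4\}$, define $s_i$ and $W_i$ using $f'$.
By symmetry, $f-f'>\theta$ on $W_i$ and $2(a-a')[s_i]>\theta$.
The four arcs are therefore disjoint, and $s_1,s_2,s_3,s_4$ are in cyclic order.
This contradicts the compatibility of $a$ and $a'$.
\qed
\end{proof}

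\subsection{Representing a Family by a Planar Triangulation}

\begin{definition}
\label{def:map}
Let $\cA$ be a family of zigzag vectors of length $k$.
A {\bf map} of $\cA$ is a triangulated disk with boundary vertices $o_0,\dots,o_{k-1}$ in this order, together with a zigzag vector $a_x$ of length $k$ for each vertex $x$, such that:
\begin{enumerate}
\item[(a)] every member of $\cA$ differs from some $a_x$ by a constant;
\item[(b)] the vectors of adjacent vertices differ in at most two steps;
\item[(c)] for every vertex $x$ and position $j$ there is a {\bf $j$-descending path} from $x$ to $o_j$. This is a path such that, for each $i$, the value $a_y[j]-a_y[i]$ never increases as $y$ moves along it.
\end{enumerate}
\end{definition}

A $j$-descending path plays the role of a shortest path to position $j$.

\begin{lemma}
\label{lem:map}
Every compatible family $\cA$ of zigzag vectors of length $k\ge4$ has a map with $O(k^2)$ triangles.
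\end{lemma}
\begin{proof}
Up to a constant, a zigzag vector is determined by the set of its steps that equal $+1$.
This is a $(k/2)$-subset of $\Z_k$.

We claim that the sets $I,I'$ of two members $a,a'$ of $\cA$ are weakly separated.
Otherwise $g=a-a'$ rises, falls, rises and falls at four steps in cyclic order.
Then there are two disjoint arcs on each of which $g$ is constant and larger than at the two neighbouring positions.
Choose $\theta$ slightly below the lower of these two values.
The two neighbours of the lower arc, together with one position from each arc, violate compatibility.

Extend the sets of $\cA$ to a maximal collection $\cC$, and take the disk of Lemma~\ref{lem:ops}, with $o_j=J_j$.
Give each $I\in\cC$ its zigzag vector $a_I$, normalized by $a_I[0]=0$.
Properties (a) and (b) are immediate.

For (c), rank the elements of $\Z_k$ in the order $j+1,j+2,\dots,j$.
Place $v_i$ at $(\rho,\rho^2)$, where $\rho$ is the rank of $i$.
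In the resulting drawing, the first coordinate of $I$ is the sum of its ranks, so $J_j$ is the unique leftmost vertex.
Every other vertex has a neighbour strictly to its left, because the segment from it to $J_j$ starts within one of its triangles.
Hence every vertex is joined to $J_j$ by a path that always moves to the left.
Each edge of this path replaces an element by one of smaller rank, and so does not decrease $|I\cap\{j+1,\dots,i\}|$ for any $i\ne j$.
Since
\[
a_I[i]-a_I[j]=2\,|I\cap\{j+1,\dots,i\}|-|\{j+1,\dots,i\}|,
\]
the path is $j$-descending.
\qed
\end{proof}

\subsection{Partitioning the Triangulation into Regions}

A \emph{region} is a set of triangles that is connected through shared edges.
Its \emph{vertices} are those of its triangles.
The \emph{perimeter} of a set of triangles is the number of edges that belong to exactly one of them.
Like Bose et al.~\cite{bchmm}, we obtain regions from separators of the dual graph.
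We need some extra work to ensure that the regions are few as well as connected.

\begin{lemma}
\label{lem:regions}
Let $\cA$ be a compatible family of zigzag vectors of length $k\ge4$, and let $\delta$ be an integer with $1\le\delta\le k$.
Then $\cA$ has a map whose triangles are partitioned into $O(k^2/\delta^2)$ regions, each of perimeter $O(\delta)$.
\end{lemma}
\begin{proof}
Start with the map of Lemma~\ref{lem:map}.
Its dual graph, without the outer face, has maximum degree $3$.
Attach a path of $\delta$ dummy nodes to each triangle that has a boundary edge.
The graph still has $O(k^2)$ nodes, and we apply Lemma~\ref{lem:rdiv} to it with $r=\delta^2$.
A piece contains only $O(\delta)$ triangles with a boundary edge.
Indeed, for each such triangle, either the piece contains its entire dummy path, or the triangle or a node of that path is shared by this piece with another.

Assign each triangle to one piece containing it.
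If two adjacent triangles are assigned to different pieces, then each of these pieces shares at least one of the two triangles with another piece.
The triangles assigned to a piece thus have perimeter $O(\delta)$.
Splitting these sets into connected components gives regions of perimeter $O(\delta)$ each and $O(k^2/\delta)$ in total.

Next, surround the disk by a ring of $2k$ triangles.
For each $j$, add a vertex $o'_j$ with the same vector as $o_j$, and join it to $o_j$, $o_{j+1}$ and $o'_{j+1}$.
The result is again a map of $\cA$, with boundary vertices $o'_j$.
Cut the ring into $\lceil k/\delta\rceil$ regions of perimeter $O(\delta)$, called \emph{strips}.

Call a region \emph{large} if it is a strip or has perimeter at least $\delta$, and \emph{small} otherwise.
While two small regions share an edge, merge them.
Each perimeter remains $O(\delta)$ and the total does not grow, so we end with $O(k^2/\delta^2)$ large regions.
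Every perimeter edge of a small region is now shared with a large region.
The adjacency graph of the regions is planar, so by Euler's formula only $O(k^2/\delta^2)$ small regions have three or more neighbours.
We keep these.

A small region with one neighbour is added to that neighbour.
For those with two neighbours, form a graph on the large regions by joining each such pair of neighbours.
This graph is planar, so it can be oriented with out-degree at most $5$.
Add each small region with two neighbours to the tail of the corresponding edge.
Every new perimeter edge of a large region was a perimeter edge of one of its at most five out-neighbours.
Hence all perimeters remain $O(\delta)$.
\qed
\end{proof}

We say that step $i$ \emph{varies} in a region if the vectors of its vertices do not all agree on step $i$.

\begin{lemma}
\label{lem:vary}
In any map, at most $2p$ steps vary in a region of perimeter $p$.
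\end{lemma}
\begin{proof}
Call an edge an \emph{$i$-edge} if the vectors of its endpoints differ in step $i$.
Every vertex $x$ is joined to the boundary by a path with no $i$-edge.
To see this, take an $i$-descending path if step $i$ of $a_x$ is $-1$, and an $(i-1)$-descending path if it is $+1$.

Each triangle has either zero or two $i$-edges, so the duals of the $i$-edges form cycles and paths that end at the boundary.
A cycle would cut some vertex off from the boundary, so there are only paths.
If step $i$ varies in a region, then one of its triangles has an $i$-edge.
Following the dual path from there, we reach an $i$-edge on the perimeter of the region.
Each edge is an $i$-edge for at most two values of $i$.
\qed
\end{proof}

\subsection{An Index Supporting Minimum Sum Queries}
\label{sec:index}

Fix a map whose triangles are partitioned into $m$ regions, and an arbitrary vector $b$ of length $k$.
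Fix also an integer $\ell$ with $1\le\ell\le2k$, and cut $0,\dots,k-1$ into consecutive \emph{blocks} of $\ell$ positions, of which the last may be shorter.
Let $f(c)$ be the first position of block $c$.

For a vertex $x$ of the map, let $\site(x)$ be the smallest position $j$ that minimizes $a_x[j]+b[j]$.
If $\site(x)$ lies in block $c$, define
\begin{equation}
\label{eq:gap}
\gap(x)=\min_{j\in c}\bigl(a_x[j]+b[j]\bigr)-a_x[f(c)].
\end{equation}
This is the correction that turns the single entry $a_x[f(c)]$ into the minimum sum.
For a region $R$ and a block $c$, let
\[
M[R,c]=\min\{\gap(x): x\text{ is a vertex of }R\text{ and }\site(x)\in c\},
\]
where the minimum of the empty set is $\infty$.
The next lemma is the key to compressing this table: any two of its rows cross at most twice.

\begin{lemma}
\label{lem:cross}
Let $R$ and $R'$ be distinct regions.
There are no blocks $c_1<c_2<c_3<c_4$ such that $M[R,c]<M[R',c]$ for $c=c_1,c_3$ and $M[R,c]>M[R',c]$ for $c=c_2,c_4$.
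\end{lemma}
\begin{proof}
Let $x$ be a vertex, let $j=\site(x)$, and let $y$ lie on a $j$-descending path from $x$.
For every $i$ we have $a_y[i]-a_y[j]\ge a_x[i]-a_x[j]$.
Hence $j$ minimizes $a_y+b$, and every minimizer of $a_y+b$ also minimizes $a_x+b$.
It follows that $\site(y)=j$.
Taking $i=f(c)$, where $c$ is the block of $j$, we also get $\gap(y)\le\gap(x)$.

Suppose that the four blocks exist.
For $t\in\{1,3\}$, let $x_t$ be a vertex of $R$ that attains $M[R,c_t]$, and let $P_t$ be a $\site(x_t)$-descending path from $x_t$ to the boundary.
Every vertex of $P_t$ has its site in $c_t$ and has gap less than $M[R',c_t]$.
Thus $P_t$ contains no vertex of $R'$, and so it avoids all closed triangles of $R'$.
In the same way, for $t\in\{2,4\}$ we obtain a path $P_t$ from a vertex $x_t$ of $R'$ to the boundary that avoids all closed triangles of $R$.
The four paths are disjoint, as their vertices have sites in different blocks.

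Since $R$ is connected through shared edges, a curve through its interior joins $x_1$ to $x_3$.
Likewise, a curve through the interior of $R'$ joins $x_2$ to $x_4$.
Extend the first curve by $P_1$ and $P_3$, and the second by $P_2$ and $P_4$.
We obtain two disjoint curves in the disk whose endpoints alternate along its boundary, which is impossible.
\qed
\end{proof}

\begin{lemma}
\label{lem:table}
The table $M$ can be encoded in $O(m^2+k)$ words.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cross}, for each pair of rows $\{R,R'\}$ there is a cyclic interval of columns, possibly empty, that contains every column where $R$ has the smaller entry and no column where $R'$ does.
We store these intervals in $O(m^2)$ words.
We say that $R$ \emph{precedes} $R'$ in the columns of the interval, and that $R'$ precedes $R$ in the other columns.
A row with a strictly smaller entry always precedes a row with a larger one.

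Each $a_x$ is zigzag, so by (\ref{eq:gap}) every finite entry of column $c$ is within $\ell-1$ of $\min_{j\in c}b[j]$.
A column therefore has at most $2\ell$ distinct entries, including $\infty$.
We store these values in increasing order, with their multiplicities.
For the $\lceil k/\ell\rceil$ columns this takes $O(k)$ words.

To recover $M[R,c]$, count the number $w$ of rows that precede $R$ in column $c$.
They include all rows with a smaller entry, and neither $R$ nor any row with a larger entry.
Hence $M[R,c]$ is the $(w+1)$st smallest entry of the column, counted with multiplicity.
\qed
\end{proof}

We can now shorten one of the two labels by a polynomial factor, while the other grows only logarithmically.

\begin{lemma}
\label{lem:index}
Let $\cA$ be a compatible family of zigzag vectors of length $k\ge4$.
We can assign a {\bf sample} of $O(k^{3/4}\lg k)$ words to each $a\in\cA$, and an {\bf index} of $O(k\lg k)$ words to every vector $b$ of length $k$, so that $\min(a+b)$ can be computed from the sample of $a$ and the index of $b$.
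\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:regions} with $\delta=\lceil k^{3/4}\rceil$, and number the $m=O(\sqrt k)$ regions.
The index of $b$ consists of the tables $M$ for the block lengths $\ell=1,2,4,\dots,2^{\lg k}$.
By Lemma~\ref{lem:table}, it takes $O((m^2+k)\lg k)=O(k\lg k)$ words.

For $a\in\cA$, choose a vertex $x$ such that $a-a_x$ is constant, and a region $R$ that has $x$ as a vertex.
By Lemma~\ref{lem:vary}, $O(\delta)$ steps vary in $R$.
Cutting at these steps divides $0,\dots,k-1$ into $O(\delta)$ intervals, on each of which the vectors of all vertices of $R$ are parallel.
Split each interval into $O(\lg k)$ blocks of the above lengths.
The sample of $a$ consists of the number of $R$, the list of these blocks, and the entry $a[f(c)]$ for each listed block $c$.
It does not depend on $b$.

The decoder returns the minimum of $a[f(c)]+M[R,c]$ over the listed blocks, reading each $M[R,c]$ from the table for its block length.
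If $M[R,c]$ is finite, it equals $\gap(y)$ for some vertex $y$ of $R$ with $\site(y)\in c$.
Since $a_y$ and $a$ are parallel on $c$, equation (\ref{eq:gap}) gives
\[
a[f(c)]+M[R,c]=\min_{j\in c}\bigl(a[j]+b[j]\bigr).
\]
The listed block that contains $\site(x)$ has a finite entry, and it contains a minimizer of $a+b$.
The returned value is therefore $\min(a+b)$.
\qed
\end{proof}

\subsection{The Two-Level Partitioning Scheme}

The index is still longer than the vector $b$.
When $b$ also comes from a compatible family, we partition the map of that family first.
Each top-level region yields an instance with shorter vectors, to which we apply Lemma~\ref{lem:index} with its own bottom-level partition.

\begin{theorem}
\label{thm:vectors}
Let $\cA$ and $\cB$ be compatible families of $1$-smooth vectors of length $k\ge2$.
Their members can be given labels of $O(k^{8/9}\lg k)$ words so that, for all $a\in\cA$ and $b\in\cB$, the value $\min(a+b)$ can be computed from the labels of $a$ and $b$.
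\end{theorem}
\begin{proof}
By Lemma~\ref{lem:tent} with $L=1$, we may assume that both families are zigzag and that $k\ge4$.
Let $q=\lceil k^{8/9}\rceil$, and apply Lemma~\ref{lem:regions} to $\cB$ with $\delta=q$.
This gives $O(k^2/q^2)$ regions.
Assign each $b\in\cB$ to a region that has a vertex whose vector differs from $b$ by a constant.

Consider a region $R$, and let $h$ be the vector of one of its vertices.
Cut the cycle $\Z_k$ at the steps that vary in $R$, adding arbitrary cuts if there are fewer than two.
By Lemma~\ref{lem:vary}, we obtain arcs $A_0,\dots,A_{t-1}$ in cyclic order, with $t=O(q)$.
If $b$ is assigned to $R$, then $b-h$ is constant on each $A_s$, and we let $b^R[s]$ be this constant.
The vector $b^R$ is $2$-smooth, since $b$ and $h$ are zigzag.
For every $a\in\cA$, let
\[
a^R[s]=\min_{j\in A_s}\bigl(a[j]+h[j]\bigr).
\]
Then $\min(a+b)=\min(a^R+b^R)$.

The family $\{a^R:a\in\cA\}$ is compatible.
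Suppose that $a^R-\hat a^R$ is less than $\theta$ at $s_1,s_3$ and greater than $\theta$ at $s_2,s_4$, in cyclic order.
Choose $j_i\in A_{s_i}$ to minimize $a+h$ on that arc if $i$ is odd, and to minimize $\hat a+h$ if $i$ is even.
Then $(a-\hat a)[j_i]\le(a^R-\hat a^R)[s_i]$ for odd $i$, and the reverse inequality holds for even $i$.
So $a$ and $\hat a$ are not compatible, a contradiction.

By Lemma~\ref{lem:tent}, $\{\tau_2(a^R):a\in\cA\}$ is a compatible family of zigzag vectors of length $4t$.
We apply Lemma~\ref{lem:index} to it.
The label of $b$ consists of the number of its region $R$ and the index of $\tau_2(b^R)$, and takes $O(q\lg k)$ words.
The label of $a$ lists the samples of $\tau_2(a^R)$ for all regions $R$, and takes
\[
O\Bigl(\frac{k^2}{q^2}\cdot q^{3/4}\lg k\Bigr)=O(k^{8/9}\lg k)
\]
words.
The decoder selects the sample for the region of $b$, and computes $\min(\tau_2(a^R)+\tau_2(b^R))$.
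By Lemma~\ref{lem:tent}(b), this is $2\min(a+b)$.
\qed
\end{proof}

\section{Distance Queries in Planar Graphs}

We now apply Theorem~\ref{thm:vectors} to separators made of shortest paths, which were first used for labeling by Thorup~\cite{thorup}.

\subsection{Distances through a Shortest Path}

\begin{lemma}
\label{lem:path}
Let $H$ be a connected planar graph on at most $n$ vertices, and let $P$ be a shortest path of $H$ with at most $k$ vertices, where $k\ge2$.
The vertices of $H$ can be given labels of $O(k^{8/9}\lg k)$ words with the following property.
From the labels of $u$ and $v$ one can compute a number that is at least $d_H(u,v)$, and that equals $d_H(u,v)$ if some shortest $u$--$v$ path meets $P$.
\end{lemma}
\begin{proof}
If $P$ is a single vertex, store the distance to it.
Otherwise embed $H$ and cut it open along $P$.
That is, replace each edge and each inner vertex of $P$ by a left and a right copy, and attach every other edge to the copy on its side.
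The resulting connected plane graph $H'$ has a new face, bounded by a cycle $p_0,\dots,p_{t-1}$ with $t\le2k-2$.
We number this cycle so that $p_j$ and $p_{-j}$ are copies of the same vertex of $P$.
Choose one copy in $H'$ of each vertex $x$ of $H$, and let $D_x[j]$ be the distance in $H'$ from this copy to $p_j$.

The vectors $D_x$ are $1$-smooth.
They are also compatible, by the usual exchange argument.
Let $j_1,j_2,j_3,j_4$ be in cyclic order.
Take shortest paths from $x$ to $p_{j_1}$ and $p_{j_3}$, and from $y$ to $p_{j_2}$ and $p_{j_4}$.
As the four ends alternate around a face, a path from $x$ to some $p_i$ with $i\in\{j_1,j_3\}$ shares a vertex with a path from $y$ to some $p_j$ with $j\in\{j_2,j_4\}$.
Exchanging their tails gives $D_x[j]+D_y[i]\le D_x[i]+D_y[j]$.
Thus $(D_x-D_y)[j]\le(D_x-D_y)[i]$, as required.
The mirrored vectors $\bar D_x[j]=D_x[-j]$ form a compatible family as well.

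Apply Theorem~\ref{thm:vectors} twice, with $\cA=\{D_x\}$ and with $\cB=\{D_x\}$ or $\cB=\{\bar D_x\}$.
Give each vertex its labels for both roles in both instances.
The decoder returns the smaller of $\min(D_u+D_v)$ and $\min(D_u+\bar D_v)$.
Each of these is the length of a $u$--$v$ walk in $H$.

Suppose that a shortest $u$--$v$ path meets $P$.
Since $P$ is a shortest path, we may assume that they meet in a subpath.
Let $p$ be the first vertex of the $u$--$v$ path on $P$.
The part from $u$ to $p$ touches $P$ only at $p$, so it lifts to a path in $H'$ from the chosen copy of $u$ to a copy of $p$.
The part from $p$ to $v$ follows $P$ and then leaves it for good, or ends on it.
By following the appropriate side of the cut, it lifts to a path from a copy of $p$ to the chosen copy of $v$.
These copies of $p$ are equal or mirror images, so one of the two minimum sums is $d_H(u,v)$.
\qed
\end{proof}

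\subsection{The Labeling of the Vertices}

The following lemma is the separator construction of Lipton and Tarjan~\cite{lt}, with its two parts balanced differently.

\begin{lemma}
\label{lem:sep}
Let $H$ be a connected planar graph on $N$ vertices, and let $w\ge1$.
There are a set $X$ of at most $2w$ vertices and at most two shortest paths of $H$, with at most $N/w$ vertices each, whose joint removal leaves components of at most $2N/3$ vertices.
\end{lemma}
\begin{proof}
Take a BFS tree of $H$, and add an empty level before its first level and after its last.
Choose a level $l$ such that at most $N/2$ vertices lie before it and at most $N/2$ lie after it.
Among the levels with at most $w$ vertices, let $l_0$ be the last with $l_0\le l$, and let $l_1$ be the first with $l_1>l$.
Let $X$ be the union of these two levels.

A component of $H-X$ that lies before $l_0$ or after $l_1$ has at most $N/2$ vertices.
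Each level strictly between $l_0$ and $l_1$ has more than $w$ vertices, so there are fewer than $N/w$ such levels.
Give their vertices weight $1$ and all other vertices weight $0$, and apply Lemma~\ref{lem:lt} to the BFS tree.
The parts of the two tree paths that lie strictly between $l_0$ and $l_1$ are the required shortest paths.
\qed
\end{proof}

Lemmas~\ref{lem:path} and~\ref{lem:sep} together give the main result.

\begin{theorem}
\label{thm:main}
The vertices of an unweighted undirected planar graph $G$ on $n$ vertices can be given labels of $O(n^{8/17}\lg^2 n)$ bits such that the distance between any two vertices can be computed from their labels alone.
The labels can be constructed and decoded deterministically in polynomial time.
\end{theorem}
\begin{proof}
We process each component $H$ of $G$ recursively.
If $H$ has $N$ vertices, apply Lemma~\ref{lem:sep} with $w=N^{8/17}$.
Every vertex of $H$ stores an identifier of $H$, its distances in $H$ to the vertices of $X$, and its labels from Lemma~\ref{lem:path} for the two paths.
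These paths have at most $N^{9/17}$ vertices, and $(N^{9/17})^{8/9}=N^{8/17}$.
So each vertex stores $O(N^{8/17}\lg n)$ words for $H$.
We then remove $X$ and the two paths, and recurse on the components that remain.
The sizes of the graphs containing a given vertex decrease geometrically.
Its label therefore has $O(n^{8/17}\lg n)$ words, or $O(n^{8/17}\lg^2 n)$ bits.

Given the labels of $u$ and $v$, the decoder considers each graph $H$ whose identifier appears in both.
It computes $d_H(u,x)+d_H(x,v)$ for every $x\in X$, as well as the numbers given by Lemma~\ref{lem:path}.
It returns the smallest value found, or $\infty$ if there is no common identifier.

Every value is at least $d_H(u,v)\ge d_G(u,v)$.
Conversely, fix a shortest $u$--$v$ path in $G$, and let $H$ be the first graph in the recursion whose separator meets it.
The path lies entirely in $H$, so one of the values computed for $H$ is $d_G(u,v)$.

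As for the running time, the only step that is not evidently polynomial is the extension to a maximal collection in Lemma~\ref{lem:map}.
The disk of a maximal extension is connected.
So if a nonempty collection is not maximal, some set obtained from one of its members by a single exchange can be added to it.
There are polynomially many such candidates, and the process stops after $O(k^2)$ additions.
\qed
\end{proof}

We give two variants of this scheme.
The first is for graphs of small diameter.

\begin{corollary}
\label{cor:diam}
A connected unweighted planar graph $G$ with $n\ge2$ vertices and diameter $D$ has distance labels of $O(D^{8/9}\lg^3 n)$ bits.
\end{corollary}
\begin{proof}
Fix a BFS tree of $G$, and start with the set $Y$ of all vertices.
Apply Lemma~\ref{lem:lt} to $G$ with weight $1$ on $Y$ and weight $0$ elsewhere.
This gives two shortest paths of $G$ with at most $D+1$ vertices each.
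Every vertex of $Y$ stores an identifier of $Y$ and its labels from Lemma~\ref{lem:path} for these paths, taken in the whole graph $G$.
Delete the vertices of the paths from $G[Y]$, and recurse on the vertex sets of the remaining components.
There are $O(\lg n)$ levels, each contributing $O(D^{8/9}\lg n)$ words.
Correctness follows as in Theorem~\ref{thm:main}.
\qed
\end{proof}

The second variant allows edge lengths.
It improves on the $\sqrt n$ bound when they are at most $n^{1/16-\epsilon}$.

\begin{corollary}
An undirected planar graph on $n$ vertices with edge lengths in $\{1,\dots,W\}$ has distance labels of $O((nW)^{8/17}\lg^2(nW))$ bits.
\end{corollary}
\begin{proof}
Subdivide the edges into unit edges, and apply Theorem~\ref{thm:main} to the resulting graph on $O(nW)$ vertices.
\qed
\end{proof}

\section{An Application to Edit Distance}

Let $S$ and $T$ be strings of length at most $n$, and let $S(i,i']$ denote characters $i+1$ through $i'$ of $S$.
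Charalampopoulos et al.~\cite{cgmw21} designed an oracle for the edit distance between a substring of $S$ and a substring of $T$.
In the labeling version of this problem, each pair $(i,j)$ of positions receives a label.
Storing both strings in every label is a solution of at least linear length, and we can do polynomially better.

\begin{theorem}
Over any alphabet, the pairs $(i,j)$ with $0\le i\le|S|$ and $0\le j\le|T|$ can be given labels of $O(n^{8/9}\lg^3 n)$ bits such that, for $i\le i'$ and $j\le j'$, the edit distance between $S(i,i']$ and $T(j,j']$ can be computed from the labels of $(i,j)$ and $(i',j')$.
\end{theorem}
\begin{proof}
Consider the undirected alignment graph on these pairs.
Its horizontal and vertical edges have length $1$.
The diagonal from $(x-1,y-1)$ to $(x,y)$ has length $0$ if $S[x]=T[y]$, and length $1$ otherwise.

An optimal alignment gives a path from $(i,j)$ to $(i',j')$ whose length is the edit distance.
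To see that no path is shorter, let $\phi(x,y)$ be the edit distance between $S(i,x]$ and $T(j,y]$ if $x\ge i$ and $y\ge j$, and let $\phi(x,y)=|(x-i)-(y-j)|$ otherwise.
The two formulas agree on the boundary of this quadrant.
Across any edge, $\phi$ changes by at most the length of the edge.
Inside the quadrant this is a standard property of edit distance, and elsewhere it is immediate from the second formula.
Hence every path from $(i,j)$ to $(i',j')$ has length at least $\phi(i',j')$.

Contracting the edges of length $0$ gives an unweighted planar graph with at most $(n+1)^2$ vertices and diameter at most $2n$.
We apply Corollary~\ref{cor:diam} to it.
\qed
\end{proof}

\section{Conclusion}

We have shown that exact distance labels for unweighted planar graphs can be polynomially shorter than $\sqrt n$ bits.
The scheme arranges the distance patterns of a separator path into a planar triangulation, and partitions it at two levels.
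One label then serves as an index over a sample stored in the other.

Several questions remain.
The first is to close the gap between the exponents $1/3$ and $8/17$.
One bottleneck is the term $m^2$ in Lemma~\ref{lem:table}.
If it could be made nearly linear in $m$, the rest of our argument would give the exponent $4/9$.
It is also open whether the square-root barrier can be broken for unweighted directed planar graphs, where distance vectors need not be smooth, or for unweighted minor-free graphs, where they need not be compatible.

\end{document}
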